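\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[margin=1.08in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\PSp}{\mathrm{PSp}}
\newcommand{\FF}{\mathbb F}
\newcommand{\bG}{\mathbf G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cH}{\mathcal H}
\newcommand{\step}[2]{\par\smallskip\noindent\textbf{#1. #2.}\ }

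\title[A short proof of Thompson's conjecture for groups of Lie type]
{A Short Proof of Thompson's Conjecture for Finite Simple Groups of Lie Type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short proof that every finite simple group of Lie type is the square
of a conjugacy class. The argument works over all finite fields. It therefore
covers both the fields of order at most $8$, recently treated by Liao, Wang and
Zhang, and the larger fields treated by Ellers and Gordeev. It rests on a
congruence that forces regular semisimple classes to meet certain Bruhat cells.
No computer calculation is needed, and character tables are consulted for only
three small groups.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Thompson conjectured that each finite non-abelian simple group $S$ has a
conjugacy class $C$ with $C^2=S$. Such a class exhibits every element of $S$ as
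a commutator, so the conjecture implies that of Ore, which was proved by
Liebeck, O'Brien, Shalev and Tiep~\cite{LOST}.

The alternating groups were settled by Hs\"u~\cite{Hsu}, and the sporadic groups
by Neub\"user, Pahlings and Cleuvers~\cite{NPC}. For the linear groups, see
Lev~\cite{Lev}. The first result for all Lie types came from a Gauss
decomposition with prescribed semisimple part.

\begin{theorem}[{Ellers--Gordeev \cite[Theorem 2]{EG}}]\label{thm:EG}
Thompson's conjecture holds for the finite simple groups of Lie type whose field
parameter is greater than $8$.
\end{theorem}

Guralnick and Malle~\cite{GM} later dealt with the exceptional groups of small
rank, and Larsen and Tiep~\cite{LT} with all sufficiently large simple groups.
Recently Liao, Wang and Zhang~\cite{LWZ} treated the fields of order at most
$8$. They go through the families one at a time, combining the method
of~\cite{EG} with product theorems for cyclic matrices. For many exceptional
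groups they also need Deligne--Lusztig theory and machine calculations with
Green functions.

Our aim is to prove the theorem of~\cite{LWZ} by one short argument. No
restriction on the field is needed, so we recover Theorem~\ref{thm:EG} as well.
We count the Tits group ${}^2F_4(2)'$ among the groups of Lie type.

\begin{theorem}\label{thm:main}
Every finite non-abelian simple group $S$ of Lie type has a conjugacy class $C$
with
\[
 C^2=S.
\]
An explicit class is given for each group in
Sections~\ref{sec:classical}--\ref{sec:completion}.
\end{theorem}

The strategy is as follows. Let $x$ be a regular semisimple element of a maximal
parabolic subgroup $P$ with unipotent radical $V$. The whole coset $xV$ consists
of conjugates of $x$. A congruence modulo the defining characteristic shows that
each regular semisimple class meets each Bruhat cell of full support. Applying
it once in $P/V$ and once in the whole group, we find that certain double cosets
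$PdP$ lie in the product of the class of $x$ with \emph{any} regular semisimple
class. A third application shows that, for a good choice of $P$, every
noncentral class meets one of these double cosets. This gives
Theorem~\ref{thm:cover}. It then remains to write down one real element $x$ in
each group. The groups $\PSp_4(q)$ and $\PSU_5(q)$ need some extra linear
algebra, and $A_8$, $\PSU_3(3)$ and ${}^2F_4(2)'$ are read off from the
\textsc{Atlas}.

Several of the ideas have earlier sources. The absorption of $V$ into a
conjugacy class is due to Ellers and Gordeev~\cite{EG}, and several of our Levi
subgroups also appear in~\cite{EG,LWZ}. Reducing modulo $p$ so that only the
Steinberg character survives is the idea behind Gow's theorem~\cite{Gow}. Hecke
algebras were used to count elements of Bruhat cells by Kawanaka~\cite{Kaw}.
Results related to Lemmas~\ref{lem:cell}(i) and~\ref{lem:coxeter}(i) go back to
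Gordeev and Saxl~\cite{GS} and Ellers and Gordeev~\cite{EG2}. Step~2 in the
proof of Lemma~\ref{lem:cover} is a variant of Steinberg's cross-section
argument~\cite{St65,HL}, and a special case of the mechanism behind Lusztig's
$G$-stable pieces~\cite{Lus}. For linear groups, Theorem~\ref{thm:cover} is
close to results of Lev~\cite{Lev} and of B\"unger and Nielsen~\cite{BN}. Of all
these results only Gow's theorem is quoted in the proof.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation and standard facts}

Let $\bG$ be a simple simply connected algebraic group in characteristic $p$,
let $F$ be a Steinberg endomorphism, and put $G=\bG^F$. The facts in this
subsection can be found in~\cite{Car,MT,St68}.

The group $G$ has a split $BN$-pair with $B=UH$ and Weyl group $W=N/H$. Let
$\Phi$ be the reduced root system of $W$, with root subgroups $U_\beta$. The
simple roots $\Delta=\{\alpha_1,\alpha_2,\dots\}$ are numbered as in Bourbaki,
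and $s_i=s_{\alpha_i}$. For twisted groups these are the relative objects. The
roots of $\bG$ are called \emph{absolute}. We write $\dot w\in N$ for a
representative of $w$, and $w_0$ for the longest element. The kernel of the
action of $G$ on $G/B$ is $Z(G)$.

For $J\subseteq\Delta$ we have $W_J$, $\Phi_J$ and the parabolic subgroup $P_J$,
with Levi complement $L_J$. Put $P^\alpha=P_{\Delta\setminus\{\alpha\}}$. The
\emph{support} of $w$ is the least $J$ with $w\in W_J$. A product
$BwB\cdot Bw'B$ contains a double coset whose support is the union of the
supports of $w$ and $w'$. A \emph{Coxeter element} of $W_J$ is a product of the
$s_\beta$, $\beta\in J$, each taken once. We recall that a product of
reflections in linearly independent roots fixes only the vectors orthogonal to
all of these roots.

An element $x\in G$ is \emph{regular semisimple} if $p\nmid|C_G(x)|$.
Equivalently, $x$ lies in a maximal torus of $\bG$ and no absolute root takes
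the value $1$ on it. Semisimple elements of $G$ that are conjugate in $\bG$ are
conjugate in $G$. In particular, if the Weyl group of $\bG$ contains $-1$, then
every semisimple element of $G$ is real. A semisimple element of $P_J$ has a
$P_J$-conjugate in $L_J$.

The Steinberg character of $G$ is
\begin{equation}\label{eq:St}
 \St_G=\sum_{J\subseteq\Delta}(-1)^{|J|}\,1_{P_J}^G .
\end{equation}
Its value on a regular semisimple element is $\pm1$. Both statements also hold
for each $L_J$ in place of $G$.

\subsection{Frobenius sums and Gow's theorem}

If $x$ is a real element of a finite group $S$, then by Frobenius' formula an
element $g$ lies in $(x^S)^2$ if and only if
\begin{equation}\label{eq:frob}
 \Sigma_x(g)=\sum_{\chi\in\Irr(S)}\frac{\chi(x)^2\,\chi(g^{-1})}{\chi(1)}
\end{equation}
is nonzero. We use this for three small groups only. The next theorem is needed
only for $\PSp_4(q)$ and $\PSU_5(q)$.

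\begin{theorem}[{Gow \cite[Theorem 2]{Gow}}]\label{thm:gow}
In a finite simple group of Lie type in characteristic $p$, let $C_1$ and $C_2$
be classes of elements whose centralizers have order prime to $p$. Then $C_1C_2$
contains every nonidentity semisimple element.
\end{theorem}

\subsection{Bruhat cells and the Steinberg character}

\begin{lemma}\label{lem:cell}
Let $w\in W$ have support $\Delta$, and let $y\in G$ satisfy $p\nmid\St_G(y)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The class $y^G$ meets $BwB$. The same statement holds with $G$ replaced by
any $L_J$.
\item The class $y^G$ meets $U\dot wU$ for every representative $\dot w$ of $w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $m=\ell(w_0)$.

\step{Step 1}{A trace formula}
For $z\in W$, let $T_z$ act on functions on $G/B$ by
\[
 (T_zf)(gB)=\sum_{g'B\subseteq gBzB}f(g'B).
\]
These operators commute with the action of $G$, and
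\begin{equation}\label{eq:trace}
 \tr(yT_z)=\#\{gB: g^{-1}yg\in BzB\}.
\end{equation}
Put $q_z=|BzB/B|$, a power of $p$. We have $T_zT_{z'}=T_{zz'}$ when the lengths
add, and $T_s^2=(q_s-1)T_s+q_s$ for a simple reflection $s$. Over $\mathbb Q$,
the character $\St_G$ is afforded by the image of the idempotent belonging to
the sign character $T_s\mapsto-1$, namely
\[
 e=\Bigl(\sum_{z\in W}\frac{q_{w_0}}{q_z}\Bigr)^{-1}
   \sum_{z\in W}(-1)^{\ell(z)}\frac{q_{w_0}}{q_z}\,T_z .
\]
Since $p$ divides $q_{w_0}/q_z$ for $z\ne w_0$, it follows that
$\St_G(y)\equiv(-1)^m\tr(yT_{w_0})\pmod p$.

\step{Step 2}{Proof of (i)}
Work over $\FF_p$ and put $\pi_z=(-1)^{\ell(z)}T_z$. Then $\pi_z\pi_s$ equals
$\pi_{zs}$ if $\ell(zs)>\ell(z)$, and equals $\pi_z$ otherwise. Every simple
reflection occurs in $w$. So right multiplication by $\pi_w$ strictly increases
the length of the index $z$, unless $z=w_0$. Hence $\pi_w^m=\pi_{w_0}$. Also
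$\pi_w\pi_{w_0}=\pi_{w_0}\pi_w=\pi_{w_0}=\pi_{w_0}^2$. Thus $\pi_w-\pi_{w_0}$ is
nilpotent. It commutes with $y$, so $\tr(y\pi_w)=\tr(y\pi_{w_0})$, that is,
\begin{equation}\label{eq:cong}
 \tr(yT_w)\equiv(-1)^{\ell(w)}\St_G(y)\pmod p .
\end{equation}
By \eqref{eq:trace}, $y^G$ meets $BwB$. The argument applies unchanged to $L_J$.

\step{Step 3}{Proof of (ii)}
For $\nu\in N$, define $T_\nu$ on $\FF_p$-valued functions on $G/U$ in the same
way, using $U\nu U$. The trace of $yT_{\dot w}$ is the number of cosets $gU$
with $g^{-1}yg\in U\dot wU$, taken modulo $p$. We show that it is nonzero.

The idempotent $\varepsilon=|H|^{-1}\sum_{h\in H}T_h$ commutes with $y$ and with
every $T_\nu$. Its image is the space of functions on $G/B$, on which
$T_{\dot w}$ acts as $T_w$. By \eqref{eq:cong}, it is enough to show that
$T_{\dot w}$ is nilpotent on the kernel of $\varepsilon$.

For $s=s_\alpha$ with $\alpha\in\Delta$, choose $\dot s$ in
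$\langle U_\alpha,U_{-\alpha}\rangle$. Put
$H_s=H\cap\langle U_\alpha,U_{-\alpha}\rangle$ and
$\varepsilon_s=|H_s|^{-1}\sum_{h\in H_s}T_h$. The standard relations in
characteristic $p$ (see \cite[\S6.1]{CE} or \cite{Cab}) are
\[
 T_\nu T_{\nu'}=T_{\nu\nu'}\ \text{ when the lengths add},\qquad
 T_{\dot s}^2=-T_{\dot s}\,\varepsilon_s .
\]
Let $\cH_z$ be the span of the $T_\nu$ with $\nu\in\dot zH$, and let
$X\in\cH_z$. If $\ell(zs)>\ell(z)$, then $XT_{\dot s}\in\cH_{zs}$. Otherwise
$XT_{\dot s}=-X\varepsilon_s\in\cH_z$. As in Step~2, we get
$T_{\dot w}^m\in\cH_{w_0}$.

Since $\bG$ is simply connected, the subgroups $H_s$ generate $H$. So the
product of all the $\varepsilon_s$ is $\varepsilon$. Write $\dot w$ as a reduced
product of elements $\dot s$ followed by an element of $H$. Every $s$ occurs, so
$XT_{\dot w}=\pm X\varepsilon$ for all $X\in\cH_{w_0}$. Therefore
$T_{\dot w}^{m+1}(1-\varepsilon)=0$.
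\end{proof}

\subsection{The parabolic covering lemma}

\begin{definition}\label{def:adm}
Let $\alpha\in\Delta$ and $J=\Delta\setminus\{\alpha\}$. An element
$d\in W\setminus W_J$ is \emph{admissible for $\alpha$} if there is $v\in W_J$
with support $J$ such that $w=dv$ satisfies:
\begin{enumerate}[label=\textup{(A\arabic*)}]
\item $d\,\Phi_J^+\subseteq\Phi^+$ and $w^{-1}\Phi_J^+\subseteq\Phi^+$;
\item no orbit of $\langle w\rangle$ on $\Phi$ is contained in $\Phi_J^+$.
\end{enumerate}
\end{definition}

The first part of (A1) gives $\ell(w)=\ell(d)+\ell(v)$. In particular, $w$ has
support $\Delta$.

\begin{lemma}[Parabolic covering]\label{lem:cover}
Let $P=P^\alpha$, and let $d$ be admissible for $\alpha$. If $x\in P$ and
$y\in G$ are regular semisimple elements of $G$, then
\[
 PdP\subseteq x^Gy^G .
\]
\end{lemma}

\begin{proof}
Let $J$, $v$, $w$ be as in Definition~\ref{def:adm}. Write $P=LV$, where $L=L_J$
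and $V$ is the unipotent radical. We may assume that $x\in L$. Let $g\in PdP$.
After conjugating by an element of $P$, we have $g=\dot da$ with $a\in P$.

\step{Step 1}{A $P$-conjugate $z$ of $x^{-1}$ satisfies $gz\in BwB$}
The set $Ba^{-1}B\cdot BvB$ contains a double coset with support $J$. By
Lemma~\ref{lem:cell}(i) for $L$, it contains an $L$-conjugate of $x^{-1}$.
Conjugating further by an element of $B$, we obtain $z\in a^{-1}BvB$. Then
$gz\in\dot dBvB\subseteq BwB$, because the lengths of $d$ and $v$ add.

\step{Step 2}{For every $\gamma\in BwB$, the coset $V\gamma$ meets $y^G$}
The group $U$ normalizes $V$. After conjugating by an element of $U$, we may
therefore assume that $\gamma\in U\dot w$ for some representative $\dot w$. By
Lemma~\ref{lem:cell}(ii), $y^G$ meets $U\dot wU$, and hence it meets $U\dot w$.
So it suffices to show that the cosets $Vu\dot w$, $u\in U$, are all conjugate.

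Write $U=V\rtimes U_J$ with $U_J=U\cap L$. By (A1) we have
$\dot w^{-1}U_J\dot w\le U$. For $b\in U_J$, let $\varphi(b)$ be the projection
of $\dot w^{-1}b\dot w$ to $U_J$. This defines an endomorphism $\varphi$ of
$U_J$. For $\beta\in\Phi_J^+$, it maps $U_\beta$ to $U_{w^{-1}\beta}$ if
$w^{-1}\beta\in\Phi_J^+$, and to $1$ otherwise. By (A2), some power of $\varphi$
is trivial, so $\varphi$ fixes only the identity. The map
$b\mapsto\varphi(b)b^{-1}$ is then injective on $U_J$, and hence bijective.
Finally, for $b'=\dot w^{-1}b\dot w\in U$ we have
\[
 b'(V\dot w)b'^{-1}=Vb'b^{-1}\dot w=V\varphi(b)b^{-1}\dot w .
\]
Thus every coset $Vu\dot w$ is conjugate to $V\dot w$.

\step{Step 3}{Conclusion}
Take $\gamma=gz$. The coset $\gamma V$ is conjugate to $V\gamma$, so
$gzu\in y^G$ for some $u\in V$. Since $z\in P$ and $C_V(z)=1$, the
$V$-conjugates of $z$ are $|V|$ distinct elements of $zV$. They therefore fill
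$zV$. Hence $zu$ is conjugate to $x^{-1}$, and $g\in y^Gx^G=x^Gy^G$.
\end{proof}

\subsection{Coxeter cells}

For $g\in G$, let $\cK(g)$ be the set of nonempty $K\subseteq\Delta$ such that
$g^G$ meets $BcB$ for some Coxeter element $c$ of $W_K$.

\begin{lemma}\label{lem:coxeter}
Let $g\in G\setminus Z(G)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item The set $\cK(g)$ is not empty.
\item If $K\in\cK(g)$ and $K'\subseteq\Delta$ is $W$-conjugate to $K$, then
$K'\in\cK(g)$.
\item Let $K\in\cK(g)$, $\alpha\in\Delta$ and $P=P^\alpha$. If $\alpha\in K$,
then $g^G$ meets $Ps_\alpha P$. If $\alpha\notin K$ and the neighbours of
$\alpha$ in $K$ are $\beta_1,\dots,\beta_k$, with $k\ge1$, then $g^G$ meets
$Ps_\alpha s_{\beta_1}\cdots s_{\beta_k}s_\alpha P$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Choose $K$ minimal such that $g^G$ meets $P_K$, and assume that $g\in P_K$.
The image $\bar g$ of $g$ in $L_K$ lies in no proper parabolic subgroup, so
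$\St_{L_K}(\bar g)=\pm1$ by \eqref{eq:St}. If $K\ne\emptyset$, then $K\in\cK(g)$
by Lemma~\ref{lem:cell}(i) for $L_K$.

If $K=\emptyset$, then $g$ fixes some points of $G/B$, but not all of them. The
subgroups $P_{\{\beta\}}$ generate $G$. So some coset $aP_{\{\beta\}}$ contains
both a fixed point and a point $aB$ that is not fixed. Then
$a^{-1}ga\in P_{\{\beta\}}\setminus B=Bs_\beta B$, and $\{\beta\}\in\cK(g)$.

(ii) Let $K=zK'$, and let $c$ be a Coxeter element of $W_K$. Then $c'=z^{-1}cz$
is a Coxeter element of $W_{K'}$. The element $z$ has minimal length in
$W_Kz=zW_{K'}$, so $T_cT_z=T_{cz}=T_zT_{c'}$. Since $T_z$ is invertible over
$\mathbb Q$, we get $\tr(gT_c)=\tr(gT_{c'})$. Now use \eqref{eq:trace}.

(iii) Assume that $g\in BcB$, with $c$ a Coxeter element of $W_K$. If
$\alpha\in K$, then $BcB\subseteq Ps_\alpha P$. In the other case $c\alpha$ is a
positive root different from $\alpha$. Hence
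$\ell(s_\alpha cs_\alpha)=\ell(c)+2$, and
$\dot s_\alpha g\dot s_\alpha^{-1}\in Bs_\alpha cs_\alpha B$. The diagram is a
tree, so the $\beta_i$ lie in different components of $K$. Thus
$c=c_1s_{\beta_1}\cdots s_{\beta_k}c_2$, where $c_1,c_2\in W_K$ commute with
$s_\alpha$. The claim follows.
\end{proof}

The subsets of a diagram of type $A_{m-1}$ correspond to the compositions of
$m$. The $k$th node is absent from the subset exactly when $k$ is a partial sum
of the composition. Permuting the parts gives a conjugate subset, which we call
a \emph{rearrangement}.

\begin{lemma}\label{lem:rearr}
If $0<k<m$ and $\gcd(k,m)=1$, then every nonempty subset of $A_{m-1}$ has a
rearrangement containing the $k$th node. In particular, this holds for either
end node.
\end{lemma}

\begin{proof}
Suppose that $k$ is a partial sum for every ordering of the parts. Take a part
$a$ before position $k$ and a part $b$ after it. Move them next to position $k$
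and exchange them. As $k$ is still a partial sum, $a=b$. So all parts are equal,
and they divide both $k$ and $m$. They are then all $1$, and the subset is
empty.
\end{proof}

\section{Coverage of the Weyl group types}\label{sec:coverage}

\subsection{Admissible elements}

\begin{lemma}\label{lem:adm}
The following elements $d$ are admissible for $\alpha$:
\begin{enumerate}[label=\textup{(\roman*)}]
\item $s_\alpha$;
\item $s_\alpha s_\beta s_\alpha$, where $\beta\in\Delta$ and $s_\alpha s_\beta$
has order $m\ge4$, provided that $m>4$ or that $\beta$ has a neighbour other
than $\alpha$;
\item $s_3s_2s_4s_3$ in type $F_4$, with $\alpha=\alpha_3$;
\item $s_ns_{n-1}s_{n+1}s_n$ in type $A_{2n-1}$, $n\ge3$, with
$\alpha=\alpha_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $J=\Delta\setminus\{\alpha\}$. In (i) and (ii), $d$ is the reflection in the
positive root $\theta=\alpha$ or $\theta=s_\alpha\beta$, which lies outside
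$\Phi_J$. We claim that $(\theta,\delta)\le0$ for all $\delta\in J$, with strict
inequality for some $\delta$ in each component of $J$. This is clear in (i). In
(ii), $\theta$ is a positive combination of $\alpha$ and $\beta$, and
$(\theta,\beta)=-(\beta,\beta)\cos(2\pi/m)$. The claim then follows from the
proviso.

List each component of $J$, starting at a root with $(\theta,\delta)<0$, so that
every later root is adjacent to an earlier one. Let $v$ be the Coxeter element
of $W_J$ given by this order, and put $w=dv$. Then $v^{-1}\delta>0$ for every
$\delta\in J$ other than the starting roots.

Let $\delta\in J$. If $(\theta,\delta)=0$, then $d\delta=\delta$ and
$w^{-1}\delta=v^{-1}\delta>0$. Otherwise $d\delta\in\Phi^+\setminus\Phi_J$. This
set is stable under $W_J$, so again $w^{-1}\delta>0$. This proves (A1). The
element $w$ is a product of reflections in roots that form a basis, so it fixes
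no nonzero vector. The sum of an orbit contained in $\Phi_J^+$ would be such a
vector. This proves (A2).

(iii) The involution $d$ sends $\alpha_1$, $\alpha_2$, $\alpha_4$ to
\[
 \alpha_1+\alpha_2+2\alpha_3,\qquad \alpha_2+2\alpha_3+2\alpha_4,\qquad
 \alpha_2+\alpha_3 .
\]
So for $v=s_1s_2s_4$, both $d$ and $w^{-1}=v^{-1}d$ map $\Phi_J^+$ into
$\Phi^+\setminus\Phi_J$. This gives (A1) and (A2).

(iv) Let $\tau$ be the diagram involution. The group $W^\tau$ has type $B_n$,
with simple reflections $t_i=s_is_{2n-i}$ for $i<n$ and $t_n=s_n$. We have
$d=t_nt_{n-1}t_n$, and (ii) applied to $W^\tau$ provides an element $v$. Its
support in $W$ is $J$. Orthogonal projection to the $\tau$-fixed space maps
$\Phi$ onto a root system for $W^\tau$. It is $W^\tau$-equivariant, preserves
the signs of roots, and maps $\Phi_J$ to the subsystem of
$\langle t_1,\dots,t_{n-1}\rangle$. Hence (A1) and (A2) pass from $W^\tau$
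to~$W$.
\end{proof}

\subsection{The covering theorem}

\begin{table}[ht]
\caption{The parabolic subgroups $P_I$.}\label{tab:cover}
\small
\begin{tabular}{@{}llll@{}}
\toprule
Row&Type of $W$&$\Delta\setminus I$&Used for\\ \midrule
(a)&any&$\Delta$&$\SL_2$, $\SU_3$, $\SU_4$, ${}^2B_2$, ${}^2G_2$\\
(b)&$A_n$&$\alpha_1$&$\SL_4$, and $\SL_m$ with $m$ odd\\
(c)&$D_n$, $n\ge4$&$\alpha_{n-1},\alpha_n$&$\Spin_{2n}^+$\\
(d)&$E_6$&$\alpha_3,\alpha_5$&$E_6$\\
(e)&$E_7$, $E_8$&$\alpha_2$&$E_7$, $E_8$\\
(f)&$A_{2n-1}$, $B_n$, $n\ge3$&$\alpha_n$&
 $\SL_{2n}$, $\SU_{2n}$, $\SU_{2n+1}$, $\Sp_{2n}$, $\Spin_{2n+1}$,
 $\Spin^-_{2n+2}$\\
(g)&$F_4$&$\alpha_3$&$F_4$, ${}^2E_6$\\
(h)&dihedral of order $12$, $16$&either root&$G_2$, ${}^3D_4$, ${}^2F_4$\\
\bottomrule
\end{tabular}
\end{table}

\begin{theorem}\label{thm:cover}
Let $W$ and $I$ be as in a row of Table~\ref{tab:cover}. If $x\in P_I$ and
$y\in G$ are regular semisimple elements of $G$, then
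\[
 x^Gy^G\supseteq G\setminus Z(G).
\]
\end{theorem}

\begin{proof}
Let $g\notin Z(G)$ and choose $K\in\cK(g)$. By Lemma~\ref{lem:coxeter}(ii), we
may replace $K$ by any conjugate subset of $\Delta$. By Lemma~\ref{lem:cover},
it suffices to find $\alpha$ such that $x^G$ meets $P^\alpha$ and $g^G$ meets
$P^\alpha dP^\alpha$ for some admissible $d$. By Lemmas~\ref{lem:coxeter}(iii)
and~\ref{lem:adm}(i), we are done as soon as $x^G$ meets $P^\alpha$ for some
$\alpha\in K$.

\step{Case 1}{Rows (a)--(d)}
In row (a), any $\alpha\in K$ will do. In row (b), rearrange $K$ to contain
$\alpha_1$. In row (c), either $\alpha_n\in K$, or $K$ can be rearranged within
$\{\alpha_1,\dots,\alpha_{n-1}\}$ to contain $\alpha_{n-1}$.

In row (d), write $i$ for $\alpha_i$. Rearranging $I=\{1,2,4,6\}$ along the path
$1,3,4,2$ gives $\{1,2,3,6\}$. Rearranging this along the path $5,6$ gives
$\{1,2,3,5\}$. By symmetry, $I$ is also conjugate to $\{2,3,5,6\}$. Conjugate
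subsets have conjugate Levi subgroups, and $x^G$ meets $L_I$. So $x^G$ meets
$P^\alpha$ for every $\alpha\ne\alpha_2$. This leaves only $K=\{\alpha_2\}$,
which is conjugate to $\{\alpha_4\}$.

\step{Case 2}{Rows (e)--(h)}
Here $\Delta\setminus I=\{\alpha\}$, and we may assume that $K\subseteq I$. Each
component of $I$ has type $A$ and contains exactly one neighbour of $\alpha$.
This neighbour is an end node of its component, except in row (e), where it is
the third node of $A_6$ or $A_7$. Since $3$ is prime to $7$ and to $8$,
Lemma~\ref{lem:rearr} allows us to assume in every case that $K$ contains a
neighbour of $\alpha$.

By Lemma~\ref{lem:coxeter}(iii), $g^G$ meets $P^\alpha dP^\alpha$, where
$d=s_\alpha s_\beta s_\alpha$ or $d=s_\alpha s_\beta s_{\beta'}s_\alpha$ for
neighbours $\beta,\beta'$ of $\alpha$. If $d=s_\alpha s_\beta s_\alpha$ and
$s_\alpha s_\beta$ has order $3$, then $d=s_\beta s_\alpha s_\beta$, and we may
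replace $d$ by $s_\alpha$. All other possibilities for $d$ are listed in
Lemma~\ref{lem:adm}(ii)--(iv).
\end{proof}

Call $x\in G$ \emph{suitable} if it is regular semisimple, it has a conjugate in
a subgroup $P_I$ from Table~\ref{tab:cover}, and its image in $G/Z(G)$ is real.
For such an $x$, let $C$ be the class of this image. Theorem~\ref{thm:cover}
with $y=x$ puts every nonidentity element in $C^2$, and reality puts the
identity there. Thus
\begin{equation}\label{eq:suitable}
 x\text{ suitable}\quad\Longrightarrow\quad C^2=G/Z(G).
\end{equation}

\section{Classical groups}\label{sec:classical}

For $n\ge2$, choose $\zeta\in\FF_{q^n}^\times$ of order $1+q+\dots+q^{n-1}$. Let
$\sigma_n\in\SL_n(q)$ be multiplication by $\zeta$ on $\FF_{q^n}$. Its
eigenvalues are $\zeta_i=\zeta^{q^i}$ for $0\le i<n$. Comparing exponents with
the order of $\zeta$, we see that
\begin{equation}\label{eq:singer}
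\begin{gathered}
 \text{the $\zeta_i$ are distinct, $\zeta_i^2\ne1$, and}\\
 \text{no nonempty proper subset of the $\zeta_i$ has product $1$.}
\end{gathered}
\end{equation}

\subsection{The general case}

\begin{theorem}\label{thm:classical}
For $n\ge3$ and every $q$, each of the groups
\[
 \SL_{2n}(q),\quad \SU_{2n}(q),\quad \SU_{2n+1}(q),\quad \Sp_{2n}(q),\quad
 \Spin_{2n+1}(q),\quad \Spin^\pm_{2n+2}(q)
\]
has a suitable element.
\end{theorem}

\begin{proof}
Each group has a standard subgroup $\SL_n(q)$ in which a matrix $A$ acts on the
natural module as $\diag(A,1_r,A^{-T})$, with $r\in\{0,1,2\}$. Let $x$ be the
image of $\sigma_n$. It lies in the subgroup $P_I$ of row (f), or of row (c) in
the case of $\Spin^+_{2n+2}(q)$.

Each absolute root takes one of the values $\zeta_i^{\pm1}$, $\zeta_i^{\pm2}$,
$\zeta_i\zeta_j^{-1}$, $(\zeta_i\zeta_j)^{\pm1}$ on $x$, where $i\ne j$. Since
$n\ge3$, \eqref{eq:singer} shows that $x$ is regular semisimple.

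In the linear and unitary groups, $x$ is real because its set of eigenvalues is
closed under inversion. In the other groups, the Weyl group of $\bG$ contains a
signed permutation that negates the first $n$ coordinates. This element inverts
a maximal torus of the subgroup $\SL_n$, so $x$ is real.
\end{proof}

\subsection{The other linear and unitary groups}

\begin{theorem}\label{thm:small}
Each group in Table~\ref{tab:small} has a suitable element.
\end{theorem}

\begin{table}[ht]
\caption{Eigenvalues of $x$. Here $\lambda$ has order $q-1$.}\label{tab:small}
\begin{tabular}{@{}lllll@{}}
\toprule
$G$&Range&Eigenvalues&Order of $\xi$&Row\\ \midrule
$\SL_2(q)$&$q\ge4$&$\lambda,\ \lambda^{-1}$&&(a)\\
$\SU_3(q)$&$q\ge4$&$\lambda,\ 1,\ \lambda^{-1}$&&(a)\\
$\SU_4(q)$&$q\ge3$&$\xi,\ \xi^q,\ \xi^{-1},\ \xi^{-q}$&$q^2-1$&(a)\\
$\SL_{2n+1}(q)$&$n\ge1$&$1$ and $\xi^{q^i}$, $0\le i<2n$&$q^n+1$&(b)\\
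$\SL_4(q)$&$q\ge4$&$\lambda,\ \lambda^{-1},\ \xi,\ \xi^{-1}$&$q+1$&(b)\\
$\SL_4(3)$&&$1,\ -1,\ \xi,\ \xi^3$&$8$&(b)\\
\bottomrule
\end{tabular}
\end{table}

\begin{proof}
In the first three lines, take the diagonal matrix with the given entries, using
the antidiagonal Hermitian form in the unitary cases. It lies in $B$. In the
other lines, take a matrix over $\FF_q$ with the given eigenvalues. It has an
eigenvalue in $\FF_q$, so it fixes a line. In all cases the eigenvalues are
distinct and have product $1$. They are closed under inversion, except in
$\SL_4(3)$, where $x^{-1}$ is conjugate to $-x$.
\end{proof}

\subsection{The groups $\PSp_4(q)$ and $\PSU_5(q)$}

Here $W$ has type $B_2$, and the proviso in Lemma~\ref{lem:adm}(ii) fails. We
treat the elements that this leaves uncovered directly.

\begin{theorem}\label{thm:B2}
The groups $\PSp_4(q)$ with $q\ge3$, and $\PSU_5(q)$ with $q\ge2$, are squares
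of conjugacy classes.
\end{theorem}

\begin{proof}
Let $G$ be $\Sp_4(q)$ or $\SU_5(q)$, with natural module $E$. A bar denotes the
field automorphism attached to the form, which is trivial for $\Sp_4(q)$. By a
\emph{plane} we mean a totally isotropic subspace of dimension $2$. Let
$P=P^\alpha$ be the stabilizer of a plane, with unipotent radical $V$.

In $\Sp_4(q)$, take $x=\diag(A,A^{-T})$ with $A\in\GL_2(q)$ of order $q^2-1$. In
$\SU_5(q)$, take $x=\diag(A,1,\bar A^{-T})$ with $A\in\SL_2(q^2)$ of order
$q^2+1$. The eigenvalues of $x$ are distinct and closed under inversion. So $x$
is a real regular semisimple element of $P$. Let $C$ be the class of its image
in $G/Z(G)$.

The set $C^2$ contains $1$ and, by Theorem~\ref{thm:gow}, all semisimple
elements. It contains the image of $Ps_\alpha P$ by Lemmas~\ref{lem:cover}
and~\ref{lem:adm}(i). It also contains the image of $V$, since $V=x^{-1}(xV)$
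and $xV\subseteq x^G$.

Now let $g\in G$ be a non-semisimple element whose class misses $Ps_\alpha P$.
It suffices to show that $g^G$ meets $Z(G)V$. The assumption means that
\begin{equation}\label{eq:plane}
 \text{every plane $Y$ with $Y\cap gY\ne0$ is $g$-invariant.}
\end{equation}
By Lemma~\ref{lem:coxeter}(iii), no member of $\cK(g)$ contains $\alpha$. So
$g^G$ meets $P$ by Lemma~\ref{lem:coxeter}(i), and $g$ has an invariant plane
$X$.

\step{Step 1}{The element $g$ has an isotropic eigenvector}
Suppose not. Then $X$ is an irreducible $\langle g\rangle$-module. Since $g$ is
not semisimple, $X$ is isomorphic to $E/X^\perp$. In the unitary case, an
eigenvalue $\xi\notin\FF_{q^2}$ of $g$ on $X$ would then satisfy
$\xi^{-q}\in\{\xi,\xi^{q^2}\}$. This gives $\xi^{q+1}=1$, which is impossible.

In the symplectic case, $X$ is the only proper nonzero invariant subspace, and
$g-g^{-1}$ is invertible. Fix $e\in E\setminus X$. For $a\in X$ we have
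\[
 (e+a,\,g(e+a))=(e,ge)+(a,\,(g-g^{-1})e).
\]
This is a nonconstant affine function of $a$, because
$(g-g^{-1})e\notin X=X^\perp$. So we can choose $e\notin X$ with $(e,ge)=0$. By
\eqref{eq:plane}, the plane $\langle e,ge\rangle$ is invariant, a contradiction.

\step{Step 2}{Conclusion}
Let $e$ be any isotropic eigenvector, with eigenvalue $\lambda$. By
\eqref{eq:plane}, $g$ fixes every plane containing $e$. So it fixes every
isotropic point of $e^\perp/\langle e\rangle$, and acts on this space as a
scalar $\mu$ with $\mu\bar\mu=1$. The remaining eigenvalue of $g$ is
$\bar\lambda^{-1}$.

Suppose that $\lambda\ne\mu$. Then the $\mu$-eigenspace $E_1$ is nondegenerate
of codimension $2$, and it contains an isotropic vector $e'\ne0$. By the
previous paragraph applied to $e'$, the element $g$ is scalar on $E_1^\perp$.
Thus $g$ is semisimple, a contradiction.

Hence all eigenvalues of $g$ equal $\mu$, and the scalar $\mu$ lies in $Z(G)$.
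The map $g-\mu$ induces a linear map
$e^\perp/\langle e\rangle\to\langle e\rangle$. Its kernel has dimension at least
$1$ in the symplectic case and at least $2$ in the unitary case, so it contains
a nonzero isotropic vector. Therefore the unipotent element $\mu^{-1}g$ fixes a
plane pointwise. It then lies in a conjugate of $V$.
\end{proof}

\section{Exceptional groups}\label{sec:exceptional}

\begin{theorem}\label{thm:exceptional}
Let $G$ be of exceptional type, and not one of ${}^2B_2(2)$, $G_2(2)$,
${}^2G_2(3)$, ${}^2F_4(2)$. Then $G$ has a suitable element.
\end{theorem}

\begin{proof}
Outside type $E_6$, the Weyl group of $\bG$ contains $-1$, so reality is
automatic. We use two further remarks. First, if $x_1$ and $x_2$ have coprime
orders and lie in a common maximal torus, then a root is trivial on $x_1x_2$
only if it is trivial on both. Second, by the Borel--Tits theorem, an element
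that normalizes a nontrivial $p$-subgroup lies in a proper parabolic subgroup.

\step{Case 1}{$E_7(q)$ and $E_8(q)$}
Let $n$ be the rank and $I=\Delta\setminus\{\alpha_2\}$. Take
$x=\sigma_n\in\SL_n(q)\le L_I$. No root is orthogonal to $I$, since the
fundamental weight $\omega_2$ is not proportional to the highest root. A root
outside $\Phi_I$ pairs with the coroots of $\Phi_I$ in $\{0,\pm1\}$. It
therefore restricts to a weight of the $j$th exterior power of the natural
$\SL_n$-module, for some $j$ with $0<j<n$. By \eqref{eq:singer}, no root is
trivial on $x$. Row (e) applies.

\step{Case 2}{$F_4(q)$, $E_6(q)$ and ${}^2E_6(q)$}
In $F_4(q)$, the Levi subgroup for $I=\{\alpha_1,\alpha_2,\alpha_4\}$ contains
$\SL_3(q)\times\SL_2(q)$. Take $x=\sigma_3\sigma_2$. The two factors have the
coprime orders $q^2+q+1$ and $q+1$.

As $\alpha_1$ and $\alpha_2$ are long, the argument of Case~1 shows that a root
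trivial on $\sigma_3$ is orthogonal to both. The roots orthogonal to both form a
system of type $A_2$ containing $\alpha_4$. They pair with $\alpha_4^\vee$ in
$\{\pm1,\pm2\}$, so they are nontrivial on $\sigma_2$. Thus $x$ is a real
regular semisimple element of $F_4(q)$, and row (g) applies.

Now embed $F_4(q)$ in $E_6(q)$ and in ${}^2E_6(q)$ as the fixed points of the
graph automorphism. Every absolute root restricts to a root of $F_4$, so $x$
remains real and regular semisimple. The nodes $1,2,4$ of $F_4$ correspond to
the orbits $\{2\}$, $\{4\}$, $\{1,6\}$ of nodes of $E_6$. Hence row (d) applies
to $E_6(q)$, and row (g) to ${}^2E_6(q)$.

\step{Case 3}{$G_2(q)$ with $q\ge3$}
In the subgroup $\SL_3(q)$ generated by the long root subgroups, take $x$ with
eigenvalues $\xi,\xi^q,\xi^{-q-1}$, where $\xi$ has order $q^2-1$. It lies in a
proper parabolic subgroup of $\SL_3(q)$, and so in one of $G$. The root values
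are $\xi^{\pm k}$ with $k\in\{1,\,q-1,\,q,\,q+1,\,q+2,\,2q+1\}$. In each case
$0<k<q^2-1$. Row (h) applies.

\step{Case 4}{${}^3D_4(q)$}
A subsystem $A_1^4$ of $D_4$ gives commuting subgroups $\SL_2(q)$ and
$\SL_2(q^3)$. Take $x=x_1x_2$, where $x_1=\sigma_2\in\SL_2(q)$ and
$x_2=\diag(\xi,\xi^{-1})\in\SL_2(q^3)$ with $\xi$ of order $q^2+q+1$. Then $x$
normalizes a Sylow $p$-subgroup of $\SL_2(q^3)$.

Every absolute root outside $A_1^4$ pairs with the coroot of the first factor to
$\pm1$. So a root trivial on $x_1$ belongs to one of the other three factors.
Its value on $x_2$ is $\xi^{\pm2q^i}\ne1$. Row (h) applies.

\step{Case 5}{${}^2F_4(q)$ with $q=2^{2k+1}\ge8$}
Two orthogonal subsystems of type $B_2$ give a subgroup
${}^2B_2(q)\times{}^2B_2(q)$; see~\cite{Mal}. Take $x=x_1x_2$, with $x_1$ of
order $5$ in the first factor and $x_2$ of order $q-1$ in the second. These
orders are coprime, and $x$ normalizes a Sylow $2$-subgroup of the second
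factor.

A nonidentity element of odd order in a Suzuki group has a centralizer of odd
order. So each $x_i$ is regular in its factor. An absolute root outside the
second $B_2$ restricts on the first to a root or to half of a root, so it is
nontrivial on $x_1$. The roots of the second $B_2$ are nontrivial on $x_2$. Row
(h) applies.

\step{Case 6}{${}^2B_2(q)$ with $q\ge8$, and ${}^2G_2(q)$ with $q\ge27$}
The group $H$ is cyclic of order $q-1$ and is self-centralizing. Take $x$ to be
a generator of $H$. Row (a) applies.
\end{proof}

\section{Completion of the proof}\label{sec:completion}

Three groups remain. Thompson's conjecture is known for each of them
\cite{Hsu,GM,LWZ}, and we include a short check.

\begin{lemma}\label{lem:three}
Each of $A_8$, $\PSU_3(3)$ and ${}^2F_4(2)'$ is the square of a conjugacy class.
\end{lemma}

\begin{proof}
We take the character values from~\cite{Atlas}. In each case $x$ is real, so it
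suffices to show that the sum \eqref{eq:frob} is positive for all $g\ne1$. We
use the Cauchy--Schwarz inequality together with
$\sum_\chi|\chi(g)|^2=|C_S(g)|$.

In $A_8$, let $x$ have cycle type $(6,2)$. The characters that do not vanish at
$x$ have degrees $1,7,20,28,56,70$, and take the values $\pm1$ there. Those of
degrees $7$ and $20$ are at least $-1$ everywhere, and $|C_S(g)|\le192$. Hence
\[
 \Sigma_x(g)\ge1-\tfrac17-\tfrac1{20}
 -\sqrt{192\,(28^{-2}+56^{-2}+70^{-2})}>0.2 .
\]

In $\PSU_3(3)$, let $x$ lie in the class $3B$. The characters that do not vanish
at $x$ have degrees $1,7,7,7,14,28,28,32,32$, and take the values $\pm1$ there.
The sums are
\[
\renewcommand{\arraystretch}{1.3}
\begin{array}{c|ccccccccc}
g&2A&3A&3B&4AB&4C&6A&7AB&8AB&12AB\\ \hline
\Sigma_x(g)&\frac97&\frac9{28}&\frac{153}{112}&\frac97&\frac97&\frac97&
\frac{33}{32}&\frac67&\frac9{14}
\end{array}
\]

In ${}^2F_4(2)'$, let $x$ have order $13$. The characters that do not vanish at
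$x$ are those of degrees $1,27,27,300,675,1728$, with values $\pm1$, and the two
of degree $2048$, with values $(1\pm\sqrt{13})/2$. The characters of degree $27$
satisfy $|\chi(g)|\le5$, and $|C_S(g)|\le10240$. Hence
\[
 \Sigma_x(g)\ge1-\tfrac{10}{27}
 -\sqrt{10240\,(300^{-2}+675^{-2}+1728^{-2}+31\cdot2048^{-2})}>0.1 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Up to the usual isomorphisms in low rank, Theorems~\ref{thm:classical},
\ref{thm:small}, \ref{thm:B2} and~\ref{thm:exceptional}, together with
\eqref{eq:suitable}, give the result for $G/Z(G)$ unless $G$ is one of
\[
\begin{gathered}
 \SL_2(2),\quad \SL_2(3),\quad \SU_3(2),\quad {}^2B_2(2),\\
 \Sp_4(2),\quad \SU_4(2),\quad {}^2G_2(3),\\
 \SL_4(2),\quad \SU_3(3),\quad G_2(2),\quad {}^2F_4(2).
\end{gathered}
\]
The groups in the first line are solvable. The second line gives the simple
groups
\[
 \Sp_4(2)'\cong\PSL_2(9),\qquad \SU_4(2)\cong\PSp_4(3),\qquad
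 {}^2G_2(3)'\cong\PSL_2(8),
\]
which are covered by Theorems~\ref{thm:small} and~\ref{thm:B2}. The third line
gives $\SL_4(2)\cong A_8$, $G_2(2)'\cong\PSU_3(3)$ and ${}^2F_4(2)'$, which are
covered by Lemma~\ref{lem:three}.
\end{proof}

\end{document}
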